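\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\ls{\lesssim} \def\gs{\gtrsim} \def\lp{\lessapprox}
\def\la{\langle} \def\ra{\rangle} \def\jx{\langle x\rangle}
\def\R{\mathbb{R}} \def\C{\mathbb{C}}
\def\cD{\mathcal{D}} \def\cL{\mathcal{L}} \def\cB{\mathcal{B}}
\def\cQ{\mathcal{Q}} \def\cC{\mathcal{C}} \def\cK{\mathcal{K}}
\def\cF{\mathcal{F}} \def\cR{\mathcal{R}} \def\cM{\mathcal{M}}
\def\tP{\widetilde{\Psi}}
\def\Ol{O_{\mathrm{loc}}} \def\Od{O_{\mathrm{dec}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag} \DeclareMathOperator{\sech}{sech}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition} \newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\begin{document}
\title[Asymptotic stability of the vortex without symmetry]{On asymptotic stability and scattering for the self-dual abelian Higgs vortex without symmetry}
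\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the degree-one vortex of the self-dual abelian Higgs model on $\R^{1+2}$ is asymptotically stable under small, smooth, localized perturbations, with no symmetry assumption. The proof treats the system as a massive Dirac equation without three-wave resonances, and shows that a threshold resonance of the linearized operator is damped by radiation.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

The abelian Higgs model is the relativistic version of the Ginzburg-Landau theory of superconductivity. Its vortices describe tubes of quantized magnetic flux, and they are among the basic examples of topological solitons, see \cite{JT,MS}.

The unknowns are a field $\phi:\R^{1+2}\to\C$ and a real one-form $A$. Let $D_\mu=\partial_\mu-iA_\mu$, $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu$ and $E_j=F_{0j}$. At the self-dual coupling the equations are
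\begin{equation}\label{AH}
\left\{\begin{aligned}
&D_0^2\phi=D_jD_j\phi+\tfrac12(1-|\phi|^2)\phi,\\
&\partial_tE_j=\partial_kF_{kj}+\Im(\bar\phi D_j\phi),\qquad \partial_jE_j=\Im(\bar\phi D_0\phi).
\end{aligned}\right.
\end{equation}
The last one is the Gauss law, a constraint on the data. The system is gauge and Poincar\'e invariant. The degree-one vortex is the static solution $\Phi=U(r)e^{i\theta}$, $\mathbf A=a(r)d\theta$, where
\begin{equation}\label{eq:vortex}
U'=\frac{1-a}{r}U,\qquad a'=rB,\qquad B:=\tfrac12(1-U^2).
\end{equation}
Both $U$ and $a$ increase from $0$ to $1$ and converge exponentially. We write $v_\pm=v_1\pm iv_2$ for a vector $v$, and describe a perturbation by
\begin{equation}\label{eq:u}
u=\big(\phi-\Phi,\,-i(A-\mathbf A)_+\big),\qquad \Psi'=(D_0\phi,\,-iE_+).
\end{equation}
Far from the vortex the scalar and the gauge field have the same mass, equal to one. In particular, no particle can decay into two others.

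Smooth solutions of \eqref{AH} are global by Burzlaff and Moncrief \cite{BM}, and Tsutsumi \cite{Ts} proved asymptotic stability of the vacuum. Stuart \cite{St} described slowly moving vortices on long time intervals. Linear and orbital stability of the vortex are due to Gustafson and Sigal \cite{GS} and Gustafson \cite{Gu}. For the gradient flow, see Zhao \cite{Zh}.

Recently, L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{L1,L2,L3} proved asymptotic stability of the vortex under \emph{equivariant} perturbations. In that class the vortex cannot move, and the linearized operator has an internal mode but no threshold resonance. For moving solitons with an internal mode in one space dimension, see Chen, Li and Yang \cite{CLY}.

Here we remove the symmetry assumption. In the statement, $J^*=\chi\diag(e^{i\theta},1)$, where $\chi$ is a fixed smooth radial function which vanishes near the origin and equals one near infinity.

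\begin{thm}\label{thm:main}
For every $\delta>0$ there are $N_0,\eps_0,C>0$ with the following property. Consider Schwartz data $(u,\Psi')|_{t=0}$ which satisfy the Gauss law and
\[
\eps:=\|\jx^{N_0}(u,\Psi')|_{t=0}\|_{H^{N_0}(\R^2)}\le\eps_0 .
\]
Then there are a Lorentz boost of velocity $|\beta|\le C\eps$ and a $C^1$ curve $y$ such that the boosted solution of \eqref{AH}, evaluated at $(t,x+y(t))$ and in a suitable gauge, satisfies for $t\ge0$
\[
\|(u,\Psi')(t)\|_{L^\infty}\le C\la t\ra^{-\frac12+\delta},\qquad |\dot y(t)|\le C\la t\ra^{-1+\delta}.
\]
Moreover, there is a finite energy solution $v:\R^{1+2}\to\C^2$ of $(\partial_t^2-\Delta+1)v=0$ such that
\[
\big\|(u,\Psi')(t)-\big(J^*[v(t,\cdot+y(t))],J^*[\partial_tv(t,\cdot+y(t))]\big)\big\|_{H^1\times L^2}\le C\la t\ra^{-\frac12+\delta}.
\]
\end{thm}

Thus the solution resolves into a vortex, whose velocity converges, and free radiation. We do not claim that $y$ converges. For equivariant data, \cite{L3} needs fewer weights and gives sharper rates. We use two computer-assisted facts about the internal mode from \cite{L1}, stated in Theorem \ref{thm:L}.

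Motion is not the only new feature. Outside the equivariant class the linearized operator has a \emph{threshold resonance} which decays like $1/r$. It is a zero mode of Aharonov-Casher type \cite{AC} of a Pauli operator with integer flux; see Kova\v r\'ik \cite{Ko} for the linear theory of such operators. The spectral density at distance $s$ from the threshold is of order $s^{-1}|\log s|^{-2}$, so the linearized flow has no algebraic rate of local decay, even on the continuous subspace. We show that the resonance obeys a Fermi golden rule of its own, which we verify by hand, and that the nonlinearity damps it.

Our starting point is the idea of Bejenaru and Herr \cite{BH} for the massive Dirac-Klein-Gordon system: keep the masses in the linear part, split the spinor into half Klein-Gordon waves, and use that the resonance function is bounded below by the inverse of the \emph{lowest} frequency. We write \eqref{AH} as a Dirac equation with a Yukawa coupling to $\phi$. Their bound then gives a normal form, in the sense of \cite{Sh,OTT}, which loses no derivatives at the highest frequency and leaves only localized quadratic terms.

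Several other ingredients are known. The factorization of the linearized operator and the gauge go back to \cite{Bo,We,St}. The diagonal partner operator, and normal forms relative to the flat flow, are also used in \cite{L1,L3}. Taking the Bogomolny expressions as unknowns is familiar from Schr\"odinger maps \cite{GKT}. Radiation damping of eigenfunctions originates in \cite{Si,BP,SW}. We keep the drift inside the propagator as in \cite{Be}, and select the Lorentz frame by a topological argument in the spirit of \cite{CMM}.

The resonance is not square integrable, so there is no projection which yields the usual differential equation for its amplitude. Instead, we show that the waves emitted before and after a well chosen time are almost orthogonal. Conservation of energy then bounds the emitted radiation, and hence the amplitudes. Conservation of momentum bounds the velocity.

The paper is organized as follows. Section \ref{sect:red} contains the Dirac formulation and the normal form. Section \ref{sect:lin} contains the linear theory and the Fermi golden rule. In Section \ref{sect:nl} we prove the nonlinear estimates and Theorem \ref{thm:main}.

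\section{Reductions}\label{sect:red}

\subsection{Notation}
We write $A\ls B$ for $A\le CB$, and $A\approx B$ for $A\ls B\ls A$. The $L^2$ product $\la\cdot,\cdot\ra$ is linear in its first argument. We fix $\eta\in C_c^\infty(\{|x|<2\})$ with $\eta=1$ on the unit disc. We use the local norms
\[
|g|_{k,M}(x)=\|\la\cdot-x\ra^{-M}g\|_{H^k},\qquad |g|_k=|g|_{k,M},
\]
where in the second notation $M$ is a large number, fixed in Section \ref{sect:nl}. They dominate $|\partial^\gamma g(x)|$ for $|\gamma|\le k-2$. For $2\le p\le\infty$ and $0\le s\le M-3$ we have $\|\jx^{-s}|g|_k\|_{L^p}\ls\|\jx^{-s}g\|_{W^{k,p}}$.

The odd-numbered components of a function with values in $\C^2$ or $\C^4$ are called charged. We let $\nabla=\partial-i\mathbf A$ on charged components and $\nabla=\partial$ on the others, and we use the same convention for $D_0$. On charged components,
\begin{equation}\label{eq:polar}
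\nabla_\pm\big(e^{il\theta}g(r)\big)=e^{i(l\pm1)\theta}\Big(g'\mp\frac{l-a}{r}g\Big).
\end{equation}

\subsection{Setup of the system and Dirac structure}
Let $\Psi=(\Psi',\Psi'')$, where $\Psi'=(p,q)$ is given by \eqref{eq:u} and
\[
\Psi''=(\alpha,b)=\big(D_+\phi,\;F_{12}-\tfrac12(1-|\phi|^2)\big).
\]
We have $D_-D_+=D_jD_j+F_{12}$, $[D_0,D_+]=q$, $\bar\phi\alpha=\frac12\partial_+|\phi|^2+i(\Im\bar\phi D\phi)_+$ and $\partial_-q=\partial_tF_{12}-i\partial_jE_j$. Therefore \eqref{AH} implies
\begin{equation}\label{eq:dirac0}
\begin{aligned}
D_0p&=D_-\alpha-\phi b,&\qquad D_0\alpha&=D_+p+\phi q,\\
\partial_tq&=\partial_+b-\bar\phi\alpha,& \partial_tb&=\partial_-q+\bar\phi p .
\end{aligned}
\end{equation}
This is a Dirac equation for $\Psi$. In particular $\|\Psi\|_{L^2}$ is conserved, and $|\Psi|^2$ propagates with speed at most one. Define
\[
\cD=\begin{pmatrix}\nabla_+&\Phi\\ \bar\Phi&\partial_-\end{pmatrix},\quad
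H=i\begin{pmatrix}0&-\cD^*\\ \cD&0\end{pmatrix},\quad
w(u)=\begin{pmatrix}u_2&u_1\\ \bar u_1&0\end{pmatrix},
\]
and let $W(u)$ be built from $w(u)$ as $H$ is from $\cD$. Then \eqref{eq:dirac0} reads $iD_0\Psi=(H+W(u))\Psi$. Since $\nabla_+\Phi=0$,
\[
L:=\cD\cD^*=\diag(L_1,L_2),\qquad L_1=1-\nabla_-\nabla_+,\qquad L_2=-\Delta+U^2 .
\]
The operator $L$ is strictly positive, and $H^2+\nabla_j\nabla_j-1$ is an exponentially decaying matrix potential. The kernel of $\cD$ is spanned over $\C$ by $n_1=(U',B)$, see \cite{We,St}. We have $\|n_1\|_{L^2}^2=\pi$, and $n_1$ and $n_2=in_1$ generate the covariant translations of the vortex. We put $\cK=\cD^*L^{-1}$.

\begin{lem}\label{lem:mod}
Let $N\ge10$ and $N_0=N+10$, and let $\eps$ and $|\beta|$ be small. Apply the boost which gives the vortex the velocity $\beta$. There are a curve $y$ and a gauge such that, in the coordinates centered at $y(t)$, for all $t$
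\begin{equation}\label{eq:gauge}
\Im(\cD u)_2=0,\qquad \la u,n_1\ra=0,\qquad \|u\|_{H^1}\ls\|\Psi\|_{L^2}.
\end{equation}
The quantities $\Psi(t)\in H^N$, $y(t)$ and $\dot y(t)$ are continuous in $(t,\beta)$, and
\begin{equation}\label{eq:data}
\|\jx^N\Psi(0)\|_{H^N}\ls\eps+|\beta|,\qquad \dot y(t)=\beta+O(\eps+|\beta|^2).
\end{equation}
With $\cL=i\partial_t-H-i\dot y\cdot\nabla$ and $\Upsilon(u)=(u_1u_2,\frac12|u_1|^2)$ we have
\begin{gather}
\cL\Psi=W(u)\Psi-a_0\diag(1,0,1,0)\Psi,\qquad u=\cK(\Psi''-\Upsilon(u)),\label{eq:dirac}\\
(L_2+\Re(\bar\Phi u_1))a_0=\Im(\bar u_1p)+\dot y_j\Im(\overline{\nabla_j\Phi}\,u_1),\label{eq:a0}\\
\pi\dot y_j=\Re\big[-\la\Psi',n_j\ra+\la u,\dot y\cdot\nabla n_j\ra-\la(ia_0u_1,0),n_j\ra\big].\label{eq:y}
\end{gather}
Finally, $P_j=-\Re\la\Psi',n_j+\nabla_ju\ra$ is conserved.
\end{lem}

\begin{proof}
The solution is global by \cite{BM}. Before the boost, in the gauge $A_0=0$, it solves $\partial_tu=\Psi'$, $i\partial_t\Psi=(H+W(u))\Psi$. We use energy estimates in the regions $\{|x|\ge R+|t|,\ |t|\le R\}$, where $[\nabla,H]=O(e^{-R/2})$. They bound $\Psi$ by $C\eps R^{-N_0}$ and $u$ by $C\eps R^{1-N_0}$ in $H^{N_0}$. Together with the local theory, this gives $|\partial_{t,x}^\gamma(u,\Psi)|\ls\eps\jx^{1-N_0}$ for $|\gamma|\le N_0-2$ and $|t|\le1+|x|/2$. The same argument shows that all derivatives decay rapidly there. This region contains the boosted initial slice. On that slice the boosted vortex differs from the static one, after a gauge transformation, by an exponentially decaying function of size $O(|\beta|)$. This gives the first bound in \eqref{eq:data}, and continuity in $\beta$.

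The first two conditions in \eqref{eq:gauge} are obtained from the implicit function theorem in $H^1$, as in \cite{St}. Indeed, their linearization with respect to the gauge parameter $\vartheta\in H^2$ and the covariant translation is $(\vartheta,y)\mapsto(L_2\vartheta,\pi y_+)$. Under these conditions $\Psi''=\cD u+\Upsilon(u)$, so $u=\cK(\Psi''-\Upsilon(u))$ and $\|u\|_{H^1}\ls\|\Psi\|_{L^2}+\|u\|_{H^1}^2$. By conservation of $\|\Psi\|_{L^2}$ the decomposition persists for all times.

In the moving coordinates write $D_0=\partial_t-\dot y\cdot\nabla-ia_0$ on charged components. This gives \eqref{eq:dirac} and
\[
\Psi'=(\partial_t-\dot y\cdot\nabla)u-\dot y_jn_j-\cD^*(0,ia_0)-(ia_0u_1,0).
\]
Pairing with $n_j$ gives \eqref{eq:y}. Applying $\Im(\cD\,\cdot)_2$ gives \eqref{eq:a0}, because the Gauss law reads
\begin{equation}\label{eq:gauss}
\Im(\cD\Psi')_2=-\Im(\bar u_1p).
\end{equation}
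By the Gauss law again, $P_j$ equals the conserved momentum $-\int(\Re(\bar pD_j\phi)+E_kF_{jk})dx$. Now \eqref{eq:a0} and \eqref{eq:y} give $\pi\dot y=P+O(\|\Psi\|_{L^2}^2)$, and $\Psi'(0)=-\beta_jn_j+O(\eps+|\beta|^2)$ in $L^2$. This completes the proof of \eqref{eq:data}.
\end{proof}

\subsection{Resonance analysis}
Let $Y$ be the radial ground state of $L_2$. We fix a smooth radial $\chi$ with $|\chi|\le1$, $\chi=0$ for $r\le1$, $\chi=1$ for large $r$, and
\begin{equation}\label{eq:chi}
\int\chi Y\,dx=\int\chi UY\,dx=\int\chi B\,dx=0 .
\end{equation}
To find it, take a cutoff to $r\ge R$ with $R$ large, and add a small correction supported in $1<r<2$. This is possible because $Y,UY,B$ are integrable and real analytic in $r>0$.

Let $J$ multiply charged components by $\chi e^{-i\theta}$ and the others by $\chi$. Let $\cD_0,H_0,\cL_0$ be the operators obtained from $\cD,H,\cL$ by replacing $(\Phi,\nabla)$ with $(1,\partial)$. Then $H_0^2=1-\Delta$ and
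\begin{equation}\label{eq:J}
\cL_0J=J\cL+V+\dot y\cdot V',\qquad V=JH-H_0J,
\end{equation}
where $V,V'$ are smooth, exponentially decaying matrices.

\begin{lem}\label{lem:nf}
There are real-bilinear maps $\cB,\cQ$, independent of the solution, such that $\tP=\Psi+J^*\cB(J\Psi,J\Psi)$ satisfies
\[
\cL\tP=\cQ(\Psi,\Psi)+\cC
\]
with the following bounds. For every $M\ge3$ there is $k_0$, independent of $N$, such that for $0\le k\le N$
\begin{align*}
|\cB(g,h)|_{k,2M}+\jx^M|\cQ(g,h)|_{k,3M}&\ls|g|_{k_0}|h|_k+|g|_k|h|_{k_0},\\
|\cB(g,g)|_k&\ls\|g\|_{W^{k_0,\infty}}|g|_k .
\end{align*}
If $\|\Psi\|_{L^2}+\|\Psi\|_{W^{k_0,\infty}}$ is small, then $|\Psi|_k\approx|\tP|_k$ and
\[
|\cC|_{k,4M}\ls\big(|\Psi|_{k_0}+\jx^{-M}|\dot y|\big)|\Psi|_{k_0}|\Psi|_k .
\]
\end{lem}

\begin{proof}
Consider the flat nonlinearity $W(\cD_0^{-1}g'')h$. Split both inputs and the output with the projectors $\frac12(1\pm H_0(1-\Delta)^{-1/2})$, and separate the terms containing $g$ from those containing $\bar g$. Each piece has a resonance function $\mu=\pm\la\xi_1+\xi_2\ra\pm\la\xi_1\ra\pm\la\xi_2\ra$, and
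\begin{equation}\label{eq:nonres}
|\mu|\gs\min(\la\xi_1\ra,\la\xi_2\ra,\la\xi_1+\xi_2\ra)^{-1}.
\end{equation}
This is the non-resonance bound of \cite[Lemma 2.2]{BH}. For equal masses it follows from $\la\xi_1\ra+\la\xi_2\ra-\la\xi_1+\xi_2\ra\ge\la\xi_1\ra-|\xi_1|$. Dividing each piece by $\mu$, we obtain a translation invariant $\cB$ with
\[
\cL_0\cB(g,g)=-W(\cD_0^{-1}g'')g+i\cB(-i\cL_0g,g)+i\cB(g,-i\cL_0g).
\]
Localize the inputs to dyadic frequencies $\la\xi_j\ra\approx K_j$, say with $K_1\le K_2$. By \eqref{eq:nonres} the derivatives $\partial_{\xi_1}^{\gamma_1}\partial_{\xi_2}^{\gamma_2}$ of the symbol are $O(K_1^{C(\gamma)}K_2^{-|\gamma_2|})$. So the kernel, multiplied by $\la x_1\ra^{4M}\la x_2\ra^{4M}$, has $L^1$ norm $O(K_1^{C(M)})$. Place the low frequency factor in weighted $L^\infty$ and the other in weighted $L^2$, and sum by weighted Littlewood-Paley theory. For $M_1+M_2\le4M$, this part of $|\cB(g,h)|_{k,M_1+M_2}$ is bounded by $|g|_{k_0,M_1}|h|_{k,M_2}$, and by $\|g\|_{W^{k_0,\infty}}|h|_{k,M_2}$ if $M_1=0$. The part $K_1>K_2$ is symmetric. This proves the bounds for $\cB$. The same bounds hold for ordinary products.

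By \eqref{eq:dirac} and \eqref{eq:J}, the quadratic terms in $\cL\tP$ which contain neither $\dot y$ nor $a_0$ are
\begin{align*}
\cQ(\Psi,\Psi)={}&(1-\chi^3)W(\cK\Psi'')\Psi+J^*W\big(\cD_0^{-1}(\cD_0J-J\cD)\cK\Psi''\big)J\Psi\\
&-V^*\cB(J\Psi,J\Psi)+iJ^*\big[\cB(-iV\Psi,J\Psi)+\cB(J\Psi,-iV\Psi)\big].
\end{align*}
Each term contains a Schwartz coefficient $c$, and $|cg|_{k,M+M'}\ls\jx^{-M}|g|_{k,M'}$. The kernels of $\cK$ and $\cD_0^{-1}$ decay exponentially off the diagonal, so these operators gain one derivative in all the local norms. This proves the bound for $\cQ$.

Since $|\Upsilon(u)|_k\ls\|u\|_{H^1}|u|_{k+1}$, equations \eqref{eq:dirac} and \eqref{eq:a0} give
\begin{equation}\label{eq:ell}
\begin{gathered}
|u|_{k+1}\ls|\Psi|_k,\qquad |u-\cK\Psi''|_{k+1,2M}\ls|\Psi|_{k_0}|\Psi|_k,\\
|a_0|_{k,2M}\ls(|\Psi|_{k_0}+\jx^{-M}|\dot y|)|\Psi|_k .
\end{gathered}
\end{equation}
The remainder $\cC$ consists of $W(u-\cK\Psi'')\Psi$, the term with $a_0$ in \eqref{eq:dirac}, the terms in which $J\cL\Psi$ is an argument of $\cB$, and quadratic terms with a coefficient $\dot y\cdot V'$ or its adjoint. Its bound follows from \eqref{eq:ell} and the bilinear estimates.
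\end{proof}

\section{Spectral theory and linear estimates}\label{sect:lin}

For $A_0=0$ and $u=e^{i\theta}(v_1,v_2)$ with $v_1,v_2$ real and radial, \eqref{AH} reduces to $(\partial_t^2+\cD^*\cD)u=N_2(u)+O(u^3)$, where
\[
N_2(u)=e^{i\theta}\Big(-\tfrac32Uv_1^2+2\tfrac{1-a}{r}v_1v_2-Uv_2^2,\ \tfrac{1-a}{r}v_1^2-2Uv_1v_2\Big).
\]
We quote the following from \cite[Theorem 1.1 and Proposition 4.3]{L1}. Part ii) is the non-vanishing of the Fermi golden rule coefficient of the eigenfunction denoted there by $\mathbf Y_1$. Here and below, $\delta(T-\tau)$ denotes the spectral density of a self-adjoint operator $T$.

\begin{thm}[\cite{L1}]\label{thm:L}
i) On radial functions, $L_2$ has exactly one eigenvalue $\lambda^2$ below $1$, and $0.77<\lambda^2<0.78$.

ii) $\delta(\cD^*\cD-4\lambda^2)N_2(\cD^*(0,Y))\ne0$.
\end{thm}

We decompose into the angular sectors $e^{i(l+1)\theta}$ for $L_1$ and $e^{il\theta}$ for $L_2$. In sector $l$ and for $r\ge1$,
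\begin{equation}\label{eq:sector}
L_j-1=-\partial_r^2-r^{-1}\partial_r+l^2r^{-2}+O(e^{-r/2}).
\end{equation}
Hence there are no eigenvalues above $1$, and for $l=0$ no solution of $L_jg=g$ decays. Let $g\neq0$ be a regular, decaying solution of $L_2g=\tau g$ with $\tau\le1$ and $l\ne0$. Since $\int2Br\,dr=2$,
\[
\int2B|g|^2r\,dr<2\sup|g|^2\le2\int|gg'|dr\le\int(|g'|^2+r^{-2}|g|^2)r\,dr,
\]
which is a contradiction. Next, $L_1\ge1$, and a decaying solution of $L_1g=g$ satisfies $\nabla_+g=0$. By \eqref{eq:polar},
\[
\alpha_0=U/r
\]
is such a solution. It is the only one up to a constant, because $g/\alpha_0$ is entire and $o(r)$. This is the threshold resonance. It lies in the sector $l=-1$.

Let $\Omega=\{0,\pm\lambda,\pm1\}$ and
\[
\psi_0=(n_1,0),\quad\psi_{\pm\lambda}=(1\pm H/\lambda)(0,0,0,Y),\quad\psi_{\pm1}=(1\pm H)(0,0,\alpha_0,0).
\]
Then $H\psi_\nu=\nu\psi_\nu$, and the eigenfunctions of $H$ are $\psi_0$ and $\psi_{\pm\lambda}$. The five functions are linearly independent on the unit disc. Moreover,
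\begin{equation}\label{eq:mean}
V\psi_\nu=-(H_0-\nu)J\psi_\nu\quad\text{is a Schwartz function of mean zero.}
\end{equation}
For $|\nu|<1$ this holds because the radial components of $J\psi_\nu$ are multiples of $\chi B$, $\chi UY$ and $\chi Y$, see \eqref{eq:chi}. For $\nu=\pm1$ each component of $V\psi_\nu$ carries a factor $e^{-i\theta}$ or $e^{-2i\theta}$.

For $z\in\C^\Omega$ let $\zeta=\sum_{\nu\ne0}z_\nu\psi_\nu$. Assign the frequency $\nu$ to $z_\nu$ and $-\nu$ to $\bar z_\nu$. Collecting monomials of equal frequency, we write
\[
\cQ(\zeta,\zeta)=\sum_{\omega\in\Omega_2}Q_\omega(z),\qquad\Omega_2=\{0,\pm2\lambda,\pm2,\pm1\pm\lambda\}.
\]
The coefficients of $Q_\omega$ are Schwartz functions, and $\Omega\cap\Omega_2=\{0\}$. The reflection $\Psi\mapsto(-\Psi'(-x),\Psi''(-x))$ commutes with $H$ and $\cQ$, fixes $\zeta$, and reverses the sign of $\psi_0$. Hence $Q_0(z)\perp\psi_0$. For $\omega\in\Omega_2$ we let $R_\omega=(H-\omega-i0)^{-1}$, where $R_0$ is defined to be zero on $\psi_0$.

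\begin{pro}\label{pro:lin}
There is an integer $\sigma\ge10$ such that for $R=I$ or $R=R_\omega$, $\omega\in\Omega_2$, and $t\ge0$,
\[
\Big\|\jx^{-\sigma}\Big(e^{-itH}Rg-\sum_{\nu\in\Omega}e^{-i\nu t}c_\nu(t)\la g,\psi_\nu\ra\psi_\nu\Big)\Big\|_{L^2}\ls\la t\ra^{-1}\|\jx^\sigma g\|_{H^\sigma}.
\]
The functions $c_\nu$ depend on $R$ and satisfy $|c_\nu(t)|+\la t\ra|c_\nu'(t)|\ls1$.
\end{pro}

\begin{proof}
Call a function of small $\xi>0$ a symbol if it is bounded after applying $(\xi\partial_\xi)^s$, $s\le2$. Operators are measured from $\jx^{-\sigma}L^2$ to $\jx^\sigma L^2$. Let $e_j(\xi)=\delta(L_j-1-\xi^2)$. We claim that
\begin{equation}\label{eq:symb}
e_2,\quad e_1-\mu\,\alpha_0\otimes\alpha_0\quad\text{and}\quad\xi^2\mu\quad\text{are symbols}
\end{equation}
for a scalar function $\mu(\xi)\approx\xi^{-2}|\log\xi|^{-2}$.

We first treat large $|l|$. Let $G(\xi)=(-\Delta-\xi^2-i0)^{-1}$. Its kernel is singular at $\xi=0$ only through the constant $-\frac1{2\pi}\log\xi$. On functions without radial part, $G$ is therefore a symbol with values in weighted $H^2$, and it is continuous at $\xi=0$. We have
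\[
(L_j-1-\xi^2)\big(J^*G(\xi)J+L_j^{-1}(1-\chi^2)\big)=I+K(\xi),
\]
where $K=(L_jJ^*-J^*(1-\Delta))GJ-(1+\xi^2)L_j^{-1}(1-\chi^2)$. On the sectors $l\neq0$ this is a continuous family of compact operators on $\jx^{-\sigma}L^2$ which preserve each sector. So $\|K\|\le\frac12$ on the sectors $|l|\ge l_0$. By a Neumann series the outgoing resolvent, and hence $e_j$, is a symbol there. This remains true when $\sigma$ is increased.

Now fix $l$, let $n=|l|$, and let $g(r,\xi^2)$ be the regular solution of $L_jg=(1+\xi^2)g$, normalized at $r=0$. In terms of the Bessel functions $\mathsf J_n,\mathsf Y_n$, the functions
\[
g_1=\xi^{-n}\mathsf J_n(\xi r),\qquad g_2=\xi^n\mathsf Y_n(\xi r)-\tfrac2\pi\xi^{2n}(\log\xi)g_1
\]
are entire in $\xi^2$, with Wronskian $2/(\pi r)$. By \eqref{eq:sector} and variation of constants, $g=C_1g_1+C_2g_2$ up to an exponentially decaying error. The coefficients are analytic in $\xi^2$ near $0$ and do not both vanish. Also, $g$ and its derivatives in $\xi^2$ are polynomially bounded in $r$. The density in this sector is a constant multiple of
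\[
\frac{\xi^{2n}}{d(\xi)}\,g\otimes g,\qquad d=\big(C_1-\tfrac2\pi C_2\xi^{2n}\log\xi\big)^2+\xi^{4n}C_2^2 .
\]
If $n=0$ or $C_1(0)\ne0$, then $d\gs1$ and the density is a symbol. Otherwise $g(\cdot,0)$ decays, so it is a multiple of $\alpha_0$. In that case $n=1$, $d\approx\xi^4|\log\xi|^2$ and $g=g(\cdot,0)+O(\xi^2)$. This proves \eqref{eq:symb}.

Away from $\xi=0$ we use the limiting absorption principle for smooth long range perturbations of $-\Delta$ without positive eigenvalues \cite{JMP,Ro}. It states that, for $\sigma$ large, $e_j$ is $C^4$ with polynomially bounded derivatives as $\xi\to\infty$. By elliptic regularity all these statements hold in weighted Sobolev spaces as well. With $\iota h=(0,h)$ we have
\begin{equation}\label{eq:dens}
\delta(H-\tau)=|\tau|^{-1}(H+\tau)\,\iota\,\delta(L-\tau^2)\,\iota^*(H+\tau),\qquad|\tau|>1 .
\end{equation}

We insert this into the spectral representation of $e^{-itH}R$. The eigenvalues give constant $c_\nu$. Away from $\pm1$ we integrate by parts, using the regularity of $g$ for large $\tau$. Near $\tau=\omega$ we first write $e^{-it\tau}(\tau-\omega-i0)^{-1}=i\int_t^\infty e^{i\omega(s-t)}e^{-is\tau}ds$. Near $\pm1$ the density is an integrable scalar multiple of $\psi_{\pm1}\otimes\psi_{\pm1}$ plus a symbol. The Fourier transform in $\tau$ of a compactly supported symbol is $O(\la t\ra^{-1})$, as one sees by splitting at $|\tau|-1=1/t$. The scalar part defines $c_{\pm1}$, and $c'_{\pm1}$ is the Fourier transform of a symbol by \eqref{eq:symb}.
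\end{proof}

The propagator of $\cL_0$ is $S(t,s)g=(e^{-i(t-s)H_0}g)(\cdot+y(t)-y(s))$. Let $\cM_0=I$ and $\cM_j=i\partial_jH_0^{-1}$ for $j=1,2$. These operators are bounded and self-adjoint, and they commute with $S$.

\begin{lem}\label{lem:flat}
Let $h=\cM_je^{-itH_0}g$. Then $\|h\|_{L^\infty}\ls\la t\ra^{-1}\|g\|_{W^{3,1}}$, and if $\|\jx^2g\|_{W^{6,1}}\le1$,
\begin{equation}\label{eq:dip}
|\partial h|\ls\la t\ra^{-2}\jx,\qquad|\partial^2h|\ls\la t\ra^{-2}+\la t\ra^{-3}|x|^2 .
\end{equation}
For any interval $I$,
\begin{equation}\label{eq:TT}
\Big\|\int_IS(t,s)G(s)ds\Big\|_{L^2}^2\ls\log(2+|I|)\int_I\|G\|_{W^{3,1}}^2ds .
\end{equation}
\end{lem}

\begin{proof}
The first bound is the dispersive estimate for the Klein-Gordon equation. For \eqref{eq:dip}, use $\xi e^{\mp it\la\xi\ra}=\pm it^{-1}\la\xi\ra\partial_\xi e^{\mp it\la\xi\ra}$, integrate by parts once or twice, and apply the first bound. For \eqref{eq:TT}, expand the square and use Young's inequality.
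\end{proof}

The next lemma is the Fermi golden rule for the resonance.

\begin{lem}\label{lem:ode}
Let $\varphi$ be the regular solution of $(r^5U^{-2}\varphi')'=-3r^5U^{-2}\varphi$ with $\varphi(0)=1$. Then $\int_0^\infty(aU^2)'\varphi\,dr>0$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:tanh}
\tanh(r/2)\le U\le\tanh(\sqrt{3/8}\,r).
\end{equation}
For $r>0$ we have $\Delta\log U^2=U^2-1$, while $U_c=\tanh(cr)$ satisfies
\[
\Delta\log U_c^2=4c^2\,\frac{s\cosh s-\sinh s}{s(\cosh s-1)}\,(U_c^2-1),\qquad s=2cr .
\]
By comparison of Taylor coefficients the fraction lies in $[\frac23,1]$. Since $\log(U/U_c)$ is smooth on $\R^2$ and vanishes at infinity, the maximum principle gives \eqref{eq:tanh}. It follows that $r^2B\le1$. As $B$ decreases from $\frac12$, the function $a/r^2$ decreases and $B/2\le a/r^2\le\frac14$. Inserting \eqref{eq:tanh} into \eqref{eq:vortex} gives $B(\frac32)>0.237$ and $a(\frac32)>0.39$.

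The integral in question is $\int_0^\infty gv\,dr$, where
\[
v=r^{5/2}U^{-1}\varphi,\qquad g=hU^3r^{-3/2},\qquad h=B+2a(1-a)r^{-2}.
\]
The function $h$ decreases from $1$, and $h(\frac32)>0.44$ because $\frac38\le a(\frac32)\le\frac9{16}$. Using $4a/r^2\ge2B$ we find $-rh'\ge(1-a)U^2+a(1-U^2)$. Therefore $rg'/g\le\frac32-3a-\min(a,1-a)$, and $g$ is strictly decreasing on $[\frac32,\infty)$. The function $r^{-3/2}\tanh^3(r/2)$ increases on $(0,\frac32]$, and $g\le\frac12r^{-3/2}(\sech^2(r/2)+r^{-2})$. Hence
\begin{equation}\label{eq:num}
\begin{gathered}
g>0.0182\ \text{ on }[\tfrac12,1],\qquad g>0.0434\ \text{ on }[1,\tfrac32],\\
g(2.9)<0.0321,\qquad g(3.4)<0.0170,\qquad g(3.9)<0.0094 .
\end{gathered}
\end{equation}

Next, $v''+Gv=0$ with $G=3-B-(\frac34+2a+a^2)r^{-2}$. We have
\[
r^3G'\ge\tfrac32+4a+2a^2-2(1+a)r^2B>0,
\]
by $r^2B\le2a$ if $a\le\frac12$ and by $r^2B\le1$ otherwise. Let $0=r_0<r_1<\dots$ be the zeros of $v$. Comparison with $\sqrt r\,\mathsf J_1(\sqrt3r)$ gives $r_1>3.83/\sqrt3>2.2$.

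For odd $j$ let $\ell=\pi G(r_j)^{-1/2}$ and $v_*(s)=|v'(r_j)|\frac\ell\pi\sin(\pi s/\ell)$. Since $G$ increases, Sturm comparison gives $r_{j+1}-r_j\le\ell\le r_j-r_{j-1}$. It also gives $v(r_j-s)\ge v_*(s)$ for $0\le s\le\ell$, and $|v(r_j+s)|\le v_*(s)$ for $0\le s\le r_{j+1}-r_j$. Thus
\[
\int_{r_{j-1}}^{r_{j+1}}gv\,dr\ge\int_0^\ell\big[g(r_j-s)-g(r_j+s)\big]v_*(s)ds .
\]
The bracket is positive if $j\ge3$. Let $j=1$ and $r=r_1-s$, so that $r_1+s>4.4-r$. By monotonicity and \eqref{eq:num}, the bracket is positive for $r\ge\frac12$, exceeds $0.011$ for $1\le r\le\frac32$, and exceeds $-0.0094$ for $0\le r\le\frac12$. In the last range $2s\ge2r_1-1\ge\ell+1$, so $v_*(s-1)\ge v_*(s)$. The contribution of $s$ is therefore outweighed by that of $s-1$. Summing over odd $j$ proves the claim.
\end{proof}

\begin{pro}\label{pro:fgr}
Let $\Gamma_\omega(z)=\la\delta(H-\omega)Q_\omega(z),Q_\omega(z)\ra$. If $z_0=0$ and $z_{-\lambda}=\bar z_\lambda$, then $\Gamma_{2\lambda}(z)+\Gamma_2(z)+\Gamma_{-2}(z)\gs|z|^4$.
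\end{pro}

\begin{proof}
By homogeneity it suffices to show that $z=0$ if the three terms vanish. Let $\zeta(t)=\sum e^{-i\nu t}z_\nu\psi_\nu$ and $u=\cK\zeta''$, so that $\partial_tu=\zeta'$. By the construction of $\cQ$,
\[
\cQ(\zeta,\zeta)=W(u)\zeta+(i\partial_t-H)J^*\cB(J\zeta,J\zeta).
\]
Suppose $\Gamma_\omega(z)=0$, and let $g$ be a regular solution of $Lg=\omega^2g$ in one sector. By \eqref{eq:dens}, $Q_\omega(z)$ is orthogonal to $(H+\omega)\iota g$. The term with $\cB$ does not contribute to this pairing. Indeed, we may integrate by parts, since $g=O(r^{-1/2})$ and $\cB(J\zeta,J\zeta)=O(r^{-2})$ together with their derivatives. Hence $g$ is orthogonal to the coefficient of $e^{-i\omega t}$ in
\[
\Sigma:=-\big((i\partial_t+H)W(u)\zeta\big)''=w(\partial_tu)\partial_tu-\big(w(u)\cD^*+\cD w(u)^*\big)\zeta'' .
\]

Only $z_{\pm\lambda}$ contribute to the frequency $2\lambda$, and they correspond to a real equivariant $u$. The expression $\Sigma$ is the quadratic part of $(\partial_t^2+L)\Psi''$. Since $\Psi''=\cD u+\Upsilon(u)$, it equals $\cD N_2(u)+(\partial_t^2+L)\Upsilon(u)$ in this class. The part of frequency $2\lambda$ of the last term is orthogonal to $g$. So Theorem \ref{thm:L} ii) gives $z_\lambda=0$.

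Now $\zeta''=d(t)(\alpha_0,0)$ with $d=z_1e^{-it}+z_{-1}e^{it}$, and by \eqref{eq:polar}
\[
u=d\,(p_0,q_0),\qquad(p_0,q_0)=\cD^*(\alpha_0,0)=e^{-i\theta}(2aUr^{-2},U^2r^{-1}).
\]
The first component of $\cD w(u)^*\zeta''$ vanishes, because $\nabla_+\alpha_0=0$ and $\bar\Phi p_0+\partial_-q_0=0$. Therefore
\[
\Sigma_1=2(\dot d^2-d^2)p_0q_0=-8(z_1^2e^{-2it}+z_{-1}^2e^{2it})\,aU^3r^{-3}e^{-2i\theta}.
\]
By \eqref{eq:polar}, $g_1=e^{-2i\theta}r^2U^{-1}\varphi'$ is regular and solves $L_1g_1=4g_1$. Its product with $aU^3r^{-3}e^{-2i\theta}$ is $2\pi\int aU^2\varphi'dr$, which is nonzero by Lemma \ref{lem:ode}. Thus $z_{\pm1}=0$.
\end{proof}

\section{Nonlinear estimates and the proof of the main result}\label{sect:nl}

Fix $0<\delta\le\frac1{100}$ and $M=10\sigma$. We will choose $N$ large and then $T_0$ large. We take $|\beta|\le\beta_0:=T_0^{-101}$ and $\eps_0=\beta_0^2$, and relabel the time in the boosted frame so that it starts at $T_0$. By \eqref{eq:data} and Lemma \ref{lem:nf},
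\begin{equation}\label{eq:tiny}
\|\jx^{2\sigma}\tP(T_0)\|_{H^N}+\|\jx^N\Psi(T_0)\|_{H^N}+\sup_t\big(\|\Psi\|_{L^2}+|\dot y|\big)\le T_0^{-100}.
\end{equation}
Implicit constants will not depend on $T_0$, so any gain of a power of $t$ provides smallness. Define
\[
X=J\tP,\quad m(t)=\|\jx^{-\sigma}\tP(t)\|_{L^2},\quad\rho(t)=t^{-\frac12+\delta},\quad I_t=[\max(T_0,t/2),t].
\]
We consider the following bounds for $T_0\le t\le T_*$:
\begin{gather}
m(t)\le\rho(t),\qquad\int_{I_t}m^4ds\le\rho(t)^2,\label{B1}\\
\sup_{s\in I_t}\|X(t)-S(t,s)X(s)\|_{L^2}\le\rho(t),\label{B2}\\
\|\Psi(t)\|_{L^3}\le t^{-\frac13},\qquad\|\Psi(t)\|_{H^N}\le t,\label{B3}\\
|\dot y(t)|\le t^{-1+3\delta}.\label{B4}
\end{gather}
The main estimate is the following.

\begin{pro}\label{pro:boot}
If \eqref{B1}--\eqref{B4} hold on $[T_0,T_*]$ and $\dot y(T_*)=0$, then they all hold with strict inequality.
\end{pro}

\subsection{Estimates on dyadic time intervals}
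In this subsection we assume \eqref{B1}--\eqref{B4}. The condition $\dot y(T_*)=0$ is used only at the very end.

For quantities at time $t$ we write $A\lp B$ if $A\ls t^\epsilon B$, where $\epsilon\to0$ as $N\to\infty$. The letter $k$ denotes an order of differentiation which is independent of $N$. Only finitely many $k$ and $\epsilon$ occur, and we choose $N$ so that $\epsilon<\delta/100$ throughout. We write $g=\Ol(\Lambda)$, $g=\Od(\Lambda)$ or $g=O_1(\Lambda)$ if, respectively,
\[
\|\jx^{-\sigma}g\|_{H^k}\lp\Lambda,\qquad\|\jx^{2\sigma}g\|_{H^k}\lp\Lambda,\qquad\|g\|_{W^{k,1}}\lp\Lambda .
\]
If $\|g\|_{H^N}\ls t^2$ and $p\ge2$, splitting at frequency $t^{20/N}$ gives
\begin{equation}\label{eq:int}
\|g\|_{W^{k,p}}\lp\|g\|_{L^p}+t^{-10}.
\end{equation}
Hence $\|\Psi\|_{W^{k,3}}\lp t^{-1/3}$, and Lemma \ref{lem:nf} applies. It yields
\begin{equation}\label{eq:first}
\tP=\Ol(\rho),\quad|\Psi|_k\lp\jx^\sigma\rho,\quad\cQ(\Psi,\Psi)=\Od(\rho^2),\quad\cC=O_1(t^{-1}).
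\end{equation}
By \eqref{B4}, for $s\le t$,
\begin{equation}\label{eq:drift}
|y(t)-y(s)|\ls(t-s)t^{-1+3\delta}\le(t-s)^{\frac12}.
\end{equation}

We first describe the solution near the vortex.

\begin{lem}\label{lem:loc}
There is a $C^1$ function $z:[T_0,T_*]\to\C^\Omega$ such that
\begin{gather}
\tP=\sum_\nu z_\nu\psi_\nu-\sum_\omega R_\omega Q_\omega(z)+\Ol(t^{-1}),\qquad|(i\partial_t-\nu)z_\nu|\lp t^{-1},\label{eq:exp}\\
|z|\ls\rho,\qquad\int_{I_t}|z|^2ds\ls t^\delta,\qquad|z_0|+|z_{-\lambda}-\bar z_\lambda|\ls t^{-1+3\delta},\label{eq:z}
\end{gather}
and $|z(T_0)|\ls T_0^{-100}$.
\end{lem}

\begin{proof}
Let $\mathcal N=i\dot y\cdot\nabla\tP+\cC$ and $G=V\tP+J\cQ(\Psi,\Psi)=\Od(\rho)$. Then
\[
(i\partial_t-H_0)X=G+J\mathcal N,\qquad\cL_0X=G+O_1(t^{-1}).
\]
By the first equation, $Z=X+i\int_{T_0}^te^{-i(t-s)H_0}G\,ds$ solves $(i\partial_t-H_0)Z=J\mathcal N$. By the second,
\[
Z=S(t,T_0)X(T_0)+\int_{T_0}^tS(t,s)O_1(s^{-1})ds-i\int_{T_0}^t\big(S(t,s)-e^{-i(t-s)H_0}\big)G\,ds .
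\]
By \eqref{eq:dip} and \eqref{eq:drift} the last integrand is $\lp\jx t^{-1+6\delta}\la t-s\ra^{-1}\rho(s)$. With the dispersive estimate for the other terms, $|\partial^\gamma Z|\lp\jx t^{-1}$ for $|\gamma|\le k$. Consequently
\begin{equation}\label{eq:static}
\begin{aligned}
(i\partial_t-H)(\tP-J^*Z)&=\cQ(\Psi,\Psi)+(1-\chi^2)\mathcal N+V^*Z\\
&=\cQ(\Psi,\Psi)+\Od(t^{-1}).
\end{aligned}
\end{equation}
This equation has no drift, and its source is $\Od(\rho^2)$. Duhamel's formula and Proposition \ref{pro:lin} give a function $z^1$ with
\[
\tP=\sum z^1_\nu\psi_\nu+\Ol(\rho^2),\qquad|(i\partial_t-\nu)z_\nu^1|\lp\rho^2 .
\]
Here and below, derivatives of the remainder are recovered from \eqref{eq:int}.

By linear independence $|z^1|\ls m+t^\epsilon\rho^2$, so the first two bounds in \eqref{eq:z} hold for $z^1$ by \eqref{B1}. The bound for $z_0^1$ follows from \eqref{eq:y}, \eqref{eq:ell} and \eqref{B4}. For $\sum z^1_\nu\psi_\nu$ the quantities $b$ and $(\cD\Psi')_2$ equal $(z^1_\lambda+z^1_{-\lambda})Y$ and $-i\lambda(z^1_\lambda-z^1_{-\lambda})Y$. Thus $\Im b=0$ and \eqref{eq:gauss} give the bound for $z^1_{-\lambda}-\bar z^1_\lambda$.

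It follows that
\[
\cQ(\Psi,\Psi)=\sum_\omega Q_\omega(z^1)+\Od(t^{-\frac54}),\qquad(i\partial_t-\omega)Q_\omega(z^1)=\Od(t^{-\frac54}).
\]
For $Q(s)=Q_\omega(z^1(s))$, an integration by parts gives
\begin{align*}
-i\int_{T_0}^te^{-i(t-s)H}Q\,ds={}&-R_\omega Q(t)+e^{-i(t-T_0)H}R_\omega Q(T_0)\\
&-i\int_{T_0}^te^{-i(t-s)H}R_\omega(i\partial_s-\omega)Q\,ds .
\end{align*}
We insert this into Duhamel's formula for \eqref{eq:static}. All sources are now $\Od(s^{-1})$, and we apply Proposition \ref{pro:lin} again. This defines $z$ and proves \eqref{eq:exp} with $Q_\omega(z^1)$ in place of $Q_\omega(z)$. Comparing the two expansions gives $|z-z^1|\lp\rho^2$, which yields \eqref{eq:exp} and \eqref{eq:z}. The bound at $T_0$ follows from \eqref{eq:tiny}.
\end{proof}

By \eqref{eq:J} and \eqref{eq:exp},
\[
\cL_0X=\sum z_\nu V\psi_\nu+\sum\cF_\omega^0(z)+J\cC+\Od(t^{-1}),\qquad\cF^0_\omega=(J-VR_\omega)Q_\omega .
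\]
At frequency zero the symbol of $H_0-\omega$ is invertible, since $\omega\ne\pm1$. So there are quadratic polynomials $\Theta_\omega(z)$ of frequency $\omega$, with coefficients in $C_c^\infty$, such that $\cF_\omega=\cF_\omega^0-(H_0-\omega)\Theta_\omega$ has mean zero. For $X_1=X+\sum\Theta_\omega(z)$ we obtain
\begin{equation}\label{eq:X1}
\cL_0X_1=\cF+\cR,\qquad\cF=\sum z_\nu V\psi_\nu+\sum\cF_\omega(z),
\end{equation}
where
\begin{equation}\label{eq:R}
\cR=O_1(t^{-1}),\qquad|\cR|\lp|\Psi|_k^3+t^{-1}\jx^{-2\sigma}.
\end{equation}
By \eqref{eq:mean}, every coefficient of $\cF$ is the divergence of a Schwartz function.

Next we estimate the radiation.

\begin{lem}\label{lem:far}
The first bound in \eqref{B3} is strict. There is a function $X_2$ such that $|\Psi|_k\lp\rho\jx^{-1}+|X_2|_k$ and
\begin{equation}\label{eq:X2}
\|X_2(t)\|_{W^{k,\infty}}\ls t^{-\frac7{10}},\qquad\int_{I_t}\|X_2\|_{W^{k,6}}^3ds\lp t^{-1+\frac32\delta}.
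\end{equation}
\end{lem}

\begin{proof}
Let $\kappa=t^{-(1+\delta)/4}$ and $\psi^\kappa=(0,0,(1-\eta(\kappa x))/x_+,0)$. Put
\[
g_\nu=J\psi_\nu\quad(|\nu|<1),\qquad g_{\pm1}=J\psi_{\pm1}-(1\pm H_0)\psi^\kappa .
\]
Since $e^{-i\theta}\alpha_0=U/x_+$, each $g_\nu$ is $O(\jx^{-1})$ and is supported in $|x|\le2/\kappa$ up to a fixed Schwartz function. Since $1/x_+$ is harmonic, $\Delta\psi^\kappa=O_1(\kappa)$, so $(H_0-\nu)g_\nu=-V\psi_\nu+O_1(\kappa)$. Moreover $g_\nu$ and $t\partial_tg_\nu$ are $O_1(\kappa^{-1})$, and $\partial_xg_\nu=O_1(1)$. Thus $X_2=X-\sum z_\nu g_\nu$ satisfies
\[
\cL_0X_2=O_1(\kappa|z|+\kappa^{-1}t^{-1}).
\]
By \eqref{eq:z} this bound is $\ls t^{-3/4+\delta}$, and the integral of its square over $I_t$ is $\ls t^{(\delta-1)/2}$. The pointwise bound for $\Psi$ follows from $\tP=(1-\chi^2)\tP+J^*X$.

For $\tau=2^jT_0\le t$ let $X^\tau(t)$ be the contribution of $[\tau,\min(2\tau,t)]$ to Duhamel's formula for $X_2$, and set $X^\tau(t)=0$ for $t<\tau$. By \eqref{B2}, \eqref{eq:int} and $\|g_\nu\|_{L^2}\lp1$,
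\[
\|X^\tau(t)\|_{H^k}\ls\tau^{-\frac12+\delta+\epsilon}.
\]
The dispersive estimate gives
\[
\|X^\tau(t)\|_{W^{k,\infty}}\ls t^{-1}\tau^{\frac14+\delta+\epsilon},\qquad\int_{I_t}\|X^\tau\|_{W^{k,\infty}}^2ds\ls t^{-1}\tau^{\frac{1+\delta}2+\epsilon}.
\]
For the last bound we used Cauchy-Schwarz if $\tau\le t/8$, and Young's inequality otherwise. The initial datum contributes a wave which obeys the same bounds with $\tau=T_0$. Summing over $\tau$ and using $\|g\|_{L^6}^3\le\|g\|_{L^2}\|g\|_{L^\infty}^2$, we obtain \eqref{eq:X2}. Interpolation also gives $\|X^\tau\|_{L^3}\ls t^{-1/3}\tau^{-1/5}$. Hence
\[
\|\Psi\|_{L^3}\ls T_0^{-\frac15}t^{-\frac13}+t^\epsilon\rho+t^{\epsilon-\frac23},
\]
where the last term comes from $\cB$. This proves the first claim.
\end{proof}

\begin{lem}\label{lem:high}
The second bound in \eqref{B3} is strict.
\end{lem}

\begin{proof}
Let $h=t^{-1/4}\jx^{-3}+t^{-5/4}$. Lemma \ref{lem:far}, \eqref{B4} and Young's inequality give
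\[
\jx^{-M}|\Psi|_{k_0}+|\Psi|_{k_0}^2+\jx^{-1}|\dot y|\ls h .
\]
By Lemma \ref{lem:nf}, therefore, $|\cL\tP|_{N,4M}\ls h|\tP|_N$.

We use a Morawetz estimate. Let $\Xi=H^{N-1}\tP$, $\Lambda=-\frac i2(\frac x{\jx}\cdot\nabla+\nabla\cdot\frac x{\jx})$ and
\[
\mathcal E=C_0\big(\|H\Xi\|_{L^2}^2+\|\tP\|_{L^2}^2\big)-\Re\la H\Xi,\Lambda\Xi\ra .
\]
For $C_0$ large, $\mathcal E\approx\|\tP\|_{H^N}^2$. The flow of $H$ contributes $-\frac12\la i[H^2,\Lambda]\Xi,\Xi\ra$ to $\dot{\mathcal E}$. Recall that $H^2=1-\nabla_j\nabla_j$ up to an exponentially decaying potential. The curvature of $\nabla$ decays exponentially as well, and the Hessian of $\jx$ is at least $\jx^{-3}$. So this contribution is at most
\[
-c\|\jx^{-\frac32}\nabla\Xi\|_{L^2}^2+C\|\jx^{-\frac32}\Xi\|_{L^2}^2\le-c'\|\jx^{-\frac32}\tP\|_{H^N}^2+C'\|\tP\|_{L^2}^2,
\]
by ellipticity and interpolation. The drift enters only through $[\nabla,H]$ and $[\nabla,\Lambda]$, whose coefficients are $O(\jx^{-1})$. Together with the source it contributes $O(\int h|\tP|_N^2dx)$. The part with $t^{-1/4}\jx^{-3}$ is absorbed by the negative term. Thus $\dot{\mathcal E}\ls t^{-5/4}\mathcal E+\|\Psi\|_{L^2}^2$, and \eqref{eq:tiny} gives $\mathcal E\ls T_0^{-200}t$.
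\end{proof}

We come to the almost orthogonality of past and future radiation. Let $f(t)=S(T_0,t)X_1(t)$.

\begin{lem}\label{lem:orth}
For $4T_0\le T\le T_*$ there is $t_1\in[T/4,T/2]$ such that $|z(t_1)|^2\ls T^{-1+\delta}$ and
\[
|\la f(t)-f(t_1),\cM_jf(t_1)\ra|\lp T^{-1+\frac74\delta},\qquad t_1\le t\le T,\quad j=0,1,2 .
\]
\end{lem}

\begin{proof}
Split the right hand side of \eqref{eq:X1} into
\[
G=\cF+\eta(x/\sqrt T)\cR,\qquad G^{\rm far}=(1-\eta(x/\sqrt T))\cR .
\]

{\it Contribution of $G^{\rm far}$:} By \eqref{eq:R} and Lemma \ref{lem:far}, for $\tau\le T$,
\[
\int_{I_\tau}\|G^{\rm far}\|_{L^2}ds\lp\tau^{-1+\frac32\delta}+T^{-1}\ls\tau^{-1+\frac32\delta}.
\]
For $s\le\sqrt T/8$, finite speed of propagation and \eqref{eq:tiny} show that $\Psi(s)$ is $O(T^{-10})$ in $L^2(|x|\ge\sqrt T/2)$. By interpolation and \eqref{eq:R}, $\|G^{\rm far}(s)\|_{L^2}\ls T^{-5}$ for such $s$. So $G^{\rm far}$ contributes $\lp T^{-1/2+3\delta/4}$ to $f(t_1)$ and $\lp T^{-1+3\delta/2}$ to $f(t)-f(t_1)$, in $L^2$. On the other hand $\|f(t)-f(t_1)\|_{L^2}\ls\rho(T)$ by \eqref{B2}, and $\|f(t_1)\|_{L^2}\ls1$. We may therefore remove $G^{\rm far}$ from both factors, with an error $\lp T^{-1+7\delta/4}$.

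{\it Contribution of $G$:} By Lemma \ref{lem:flat} and \eqref{eq:tiny}, the pairing of $\int_{t_1}^tS(T_0,s)G\,ds$ with $\cM_jf(T_0)$ is $\lp T^{-1}$. Let $h(s)=|z(s)|+\sqrt T/s$. We claim that for $T_0\le s\le s'\le T$
\begin{equation}\label{eq:ker}
|\la G(s'),\cM_jS(s',s)G(s)\ra|\ls T^\epsilon\,\frac{h(s)h(s')}{\la s'-s\ra^2}.
\end{equation}
If both factors are $\cF$, we use the divergence structure on both sides, the second bound in \eqref{eq:dip}, and \eqref{eq:drift}. If exactly one factor is $\cF$, we use the first bound in \eqref{eq:dip} on $|x|\ls\sqrt T$. If neither is, we use the dispersive estimate and $\la s'-s\ra\le T$. This proves \eqref{eq:ker}.

It remains to bound the integral of the right hand side of \eqref{eq:ker} over $s\le t_1\le s'\le T$, which does not depend on $t$. Its average over $t_1\in[T/4,T/2]$ is at most
\[
CT^{\epsilon-1}\int_{T/4}^T\int_{T_0}^T\frac{h(s)h(s')}{\la s'-s\ra}\,ds\,ds'\lp T^{-1+\delta}.
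\]
Here we used \eqref{eq:z}, with Young's inequality for $s\ge T/8$ and with $\int_{T_0}^Th\ls T^{(1+\delta)/2}$ for $s\le T/8$. The average of $|z(t_1)|^2$ is $\ls T^{-1+\delta}$ as well. Chebyshev's inequality provides $t_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:boot}]
Lemmas \ref{lem:far} and \ref{lem:high} settle \eqref{B3}. For $t\le4T_0$ the other bounds are strict by \eqref{eq:tiny}. Let $T\ge4T_0$, and take $t_1$ from Lemma \ref{lem:orth}.

{\it Energy:} We have $\|\tP\|_{L^2}^2-\|\Psi\|_{L^2}^2=O(\int|\Psi|_k^3dx)$ and $\|X_1\|_{L^2}^2-\|X\|_{L^2}^2=O(\rho^3)$. Hence
\[
\|f(t)\|_{L^2}^2+\int(1-\chi^2)|\tP(t)|^2dx=\|\Psi\|_{L^2}^2+O(t^{-1+\epsilon}),
\]
and $\|\Psi\|_{L^2}$ is constant. By \eqref{eq:exp} the integral is comparable to $|z(t)|^2$, up to $O(t^{-1})$. We subtract the identities at $t$ and $t_1$, and use
\[
\|f(t)\|^2-\|f(t_1)\|^2=\|f(t)-f(t_1)\|^2+2\Re\la f(t)-f(t_1),f(t_1)\ra .
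\]
Lemma \ref{lem:orth} with $j=0$ then gives
\begin{equation}\label{eq:gain}
\|f(t)-f(t_1)\|_{L^2}^2+|z(t)|^2\lp T^{-1+\frac74\delta}=T^{-\frac\delta4}\rho(T)^2,\qquad t_1\le t\le T .
\end{equation}
This improves \eqref{B2} and, by \eqref{eq:exp}, the first bound in \eqref{B1}.

{\it Radiation damping:} Fix $\omega\in\{2\lambda,2,-2\}$. Let $\vartheta\in C_c^\infty(\R)$ be real, with $\vartheta(\omega)=1$, and supported in a small neighborhood of $\omega$. Set
\[
\mathcal I(G)=\int_{I_T}S(T_0,s)\vartheta(H_0)G(s)ds .
\]
By \eqref{eq:gain}, \eqref{eq:R} and \eqref{eq:TT}, $\|\mathcal I(\cF)\|_{L^2}^2\lp T^{-1+7\delta/4}$.

Consider a term $\mathsf z\,g$ of $\cF$, where $\mathsf z$ is a monomial of frequency $\omega'\ne\omega$. We can write $\vartheta(H_0)g=-(H_0-\omega')\tilde g$ with $\tilde g$ Schwartz. By \eqref{eq:exp}, $\mathsf z\,\vartheta(H_0)g=\cL_0(\mathsf z\tilde g)+O_1(s^{-1})$. Thus $\|\mathcal I(\mathsf zg)\|_{L^2}^2\lp\sup_{I_T}|z|^2+T^{-1}$, and we conclude from \eqref{eq:gain} that
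\begin{equation}\label{eq:rad}
\|\mathcal I(\cF_\omega(z))\|_{L^2}^2\lp T^{-1+\frac74\delta}.
\end{equation}
The left hand side equals
\[
\int_{I_T}\int_{I_T}\big\la S(s',s)\vartheta(H_0)^2\cF_\omega(z(s)),\cF_\omega(z(s'))\big\ra\,ds\,ds' .
\]
The group velocity does not vanish on the support of $\vartheta$. By \eqref{eq:drift} and non-stationary phase, the integrand and its derivatives with respect to the translation decay rapidly in $s'-s$. We remove the translation, replace $\cF_\omega(z(s))$ by $e^{i\omega(s'-s)}\cF_\omega(z(s'))$, and extend the integral in $s$ to $\R$. The three errors are $O(T^{3\delta}\rho^4)$, $O(T^{-1/4}\rho^2)$ and $O(\rho^4)$. So the left hand side of \eqref{eq:rad} is
\[
2\pi\int_{I_T}\la\delta(H_0-\omega)\cF_\omega(z),\cF_\omega(z)\ra ds+O(T^{-1}).
\]

The integrand here is $\Gamma_\omega(z)$. Indeed, it does not change if $\cF_\omega$ is replaced by $\cF^0_\omega$. For $g_\gamma=(H-\omega-i\gamma)^{-1}Q_\omega$ we have $Jg_\gamma=(H_0-\omega-i\gamma)^{-1}(JQ_\omega-Vg_\gamma)$. As $\gamma\downarrow0$, $\gamma\|g_\gamma\|_{L^2}^2$ tends to $\pi\Gamma_\omega$ and $\gamma\|Jg_\gamma\|_{L^2}^2$ tends to $\pi$ times the integrand. The two limits agree, since $g_\gamma$ is locally bounded in $L^2$.

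Proposition \ref{pro:fgr} and the last bound in \eqref{eq:z} now give
\[
\int_{I_T}|z|^4ds\lp T^{-1+\frac74\delta}.
\]
By \eqref{eq:exp}, this improves the second bound in \eqref{B1}.

{\it Momentum:} In $\la\Psi',\nabla_ju\ra$ we replace $u$ by $\cK\Psi''$, pass to the flat operators as in the proof of Lemma \ref{lem:nf}, and replace $J\Psi$ by $X_1$. The errors are cubic, or quadratic and localized, hence $\lp\rho^2$. Also $\Re\la X_1',\partial_j\cD_0^{-1}X_1''\ra=\frac12\la f,\cM_jf\ra$. So \eqref{eq:y} becomes
\[
\pi\dot y_j=P_j+\tfrac12\la f,\cM_jf\ra+O(t^\epsilon\rho^2),\qquad j=1,2 .
\]
Since $P$ is conserved, Lemma \ref{lem:orth} and \eqref{eq:gain} give $|\dot y(t)-\dot y(T)|\lp T^{-1+2\delta}$ for $t\in I_T$. We sum over dyadic intervals between $t$ and $T_*$ and use $\dot y(T_*)=0$. This gives $|\dot y(t)|\lp t^{-1+2\delta}$, which improves \eqref{B4}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
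It remains to choose the boost. Let $\mathcal O$ be the set of $(T_*,\beta)$ with $T_*\ge T_0$ and $|\beta|<\beta_0$ such that \eqref{B1}--\eqref{B4} hold strictly on $[T_0,T_*]$. By Lemma \ref{lem:mod} this set is relatively open in $[T_0,\infty)\times\R^2$, and the map $(T_*,\beta)\mapsto\dot y(T_*)$ is continuous.

This map has no zero on the relative boundary of $\mathcal O$. For $|\beta|=\beta_0$ this follows from \eqref{eq:data}, and for $|\beta|<\beta_0$ from Proposition \ref{pro:boot}. By homotopy invariance, its Brouwer degree on the slice of $\mathcal O$ at time $T_*$ does not depend on $T_*$. At $T_*=T_0$ the slice is the whole disc by \eqref{eq:tiny}, and the degree is one by \eqref{eq:data}. Hence every slice contains a $\beta$ with $\dot y(T_*)=0$, and \eqref{eq:data} shows that $|\beta|\ls\eps$. We let $T_*\to\infty$ and pass to a convergent subsequence. For the limiting $\beta$, the bounds \eqref{B1}--\eqref{B4} hold for all $t\ge T_0$.

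The bound on $\dot y$ is \eqref{B4}. Lemma \ref{lem:far} and \eqref{eq:ell} give $\|(u,\Psi)\|_{W^{k,\infty}}\lp\rho$. By \eqref{B2}, $S(T_0,t)X(t)$ converges in $L^2$ with rate $\rho$. So there is a solution $X_\infty$ of $i\partial_tX_\infty=H_0X_\infty$ with
\[
\|X(t)-X_\infty(t,\cdot+y(t))\|_{L^2}\ls\rho(t).
\]
The function $v=\cD_0^{-1}X_\infty''$ solves the free Klein-Gordon equation, and $\partial_tv=X_\infty'$. By Lemma \ref{lem:nf}, \eqref{eq:ell} and \eqref{B1},
\[
\|\Psi-J^*X\|_{L^2}+\|u-J^*\cD_0^{-1}X''\|_{H^1}\lp\rho,
\]
which proves the scattering statement. Finally, we shift the time back by $T_0$ and replace $\delta$ by $\delta/3$. \qed

\end{document}
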